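\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\sG}{\mathsf G}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Fekete sets and Smale's seventh problem]{Crystalline structure of Fekete sets and Smale's seventh problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{31C20; 52C35; 68Q25; 82B21}
\keywords{Fekete set; Abrikosov lattice; Smale's seventh problem; dislocation; separator}

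\begin{abstract}
Smale's seventh problem asks for an efficient algorithm that places $N$ points on the sphere with logarithmic energy within $c\log N$ of the minimum. We give a deterministic algorithm that runs in time $\exp(N^{1/4}\log^C N)$ and polynomial space, and reaches the minimum to within any prescribed negative power of $N$. It rests on a structure theorem: away from $\sqrt N\log^C N$ defects, a Fekete set is the image of the Abrikosov lattice under a nearly isometric real-analytic map, up to an error smaller than every power of $N$. Both results also hold for weighted Fekete sets of the Ginibre potential. The proofs use the recently constructed sharp Gaussian minorants for the triangular lattice. Whether polynomial time can be attained remains open.
\end{abstract}

\maketitle

This paper describes the crystal formed by a Fekete set precisely enough to compute it. A defect-free region, however many points it holds, turns out to be determined to high accuracy by a number of bits that is a power of $\log N$. We then search over such descriptions by cutting the sphere along curves that pass near few defects.

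\section{Fekete sets}

\subsection{Elliptic Fekete sets}
Let $\Sigma\subset\R^3$ be a sphere of area $N$. The logarithmic energy of a set $X\subset\Sigma$ of $N$ points is
\[
H(X)=\sum_{x\ne y}\log\frac1{|x-y|},
\]
the sum being over ordered pairs in $X$. A minimizer is called an \emph{(elliptic) Fekete set}. Under stereographic projection these become weighted Fekete sets for the potential $Q(z)=\log(1+|z|^2)$. Our normalization makes the distance between adjacent points of order one. Passing to the unit sphere only adds a constant to $H$.

\subsection{Smale's seventh problem}
Smale \cite{Sm} asked for an algorithm that finds $X$ with $H(X)\le \min H+c\log N$ in time polynomial in $N$. To our knowledge, the best published running time is exponential in $N$; see Beltr\'an \cite{Be}. Our main result is the following.

\begin{thm}\label{T1}
There is an absolute constant $C$ with the following property. For every $A>0$ there is a deterministic Turing machine which, on input $N$, outputs a set $X$ of $N$ rational points of the unit sphere with
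\[
H(X)\le\min H+N^{-A},
\]
using time $O(\exp(N^{1/4}\log^CN))$ and space polynomial in $N$.
\end{thm}

The proof occupies Section \ref{S:alg}. The theorem gives more than the accuracy Smale asked for, but not the running time, so it does not settle his problem.

\subsection{The Abrikosov lattice}
Let $\Lambda\subset\R^2$ be the triangular lattice of covolume one. Its minimal distance is $d=(2/\sqrt3)^{1/2}$. The algorithm depends on the next theorem.

\begin{thm}\label{T2}
Let $X\subset\Sigma$ be a Fekete set, with $N$ large. There is a set $\cD\subset\Sigma$ of at most $\sqrt N\log^CN$ points with the following property. Suppose that $x_0\in X$, $r\ge1$ and $\dist(x_0,\cD)\ge r\log^7N$. Then there exist
\begin{enumerate}
\item a linear isometry $O:\R^2\to\R^3$ and a holomorphic map $\Phi$ from the ball $\{a\in\C^2:|a|<8r\}$ to $\C^3$, real on $\R^2$, with
\[|\Phi(a)-x_0-Oa|\le 1/\log N;\]
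\item points $x_\lambda\in X$, indexed by $\lambda\in\Lambda$ with $|\lambda|\le2r$ and including all points of $X\cap B(x_0,r)$, such that
\[
|x_\lambda-\Phi(\lambda)|\le C_AN^{-A}\qquad\text{for every }A>0.
\]
\end{enumerate}
Here $C$ is absolute and $C_A$ depends only on $A$.
\end{thm}

The theorem is deduced from three lemmas in \S\ref{S:three}. It shows in particular that all but $o(N)$ points of $X$ lie at the centre of a flawless crystal of radius $N^{1/4}/\log^{C'}N$.

\subsection{The Ginibre case}
For the potential $Q(z)=|z|^2$ we rescale the droplet to the disc $\Sigma\subset\R^2$ of area $N$ centred at the origin. The weighted Fekete sets are then the minimizers of
\begin{equation}\label{gin}
H(X)=\sum_{x\ne y}\log\frac1{|x-y|}+\pi\sum_{x}|x|^2,\qquad X\subset\R^2,\quad\#X=N.
\end{equation}

\begin{thm}\label{T3}
Theorems \ref{T1} and \ref{T2} hold for the energy \eqref{gin}. In this case the output of the algorithm and the values of $O$ lie in $\R^2$, and $\Phi$ takes values in $\C^2$.
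\end{thm}

This is proved in Section \ref{S:gin}.

\subsection{A conjecture}
We expect Theorem \ref{T2} to hold for every real-analytic, strictly subharmonic potential whose droplet has smooth boundary, with distances measured in the conformal metric $\Delta Q\,|\mathrm dz|^2$. Our count of defects uses the symmetry of the sphere and of the disc, and we do not prove this extension.

\subsection{Earlier work and related topics}
Our starting point is the paper \cite{AOC} of Ameur and Ortega-Cerd\`a. They showed that weighted Fekete sets have Beurling--Landau density one in the bulk. They also raised the problem of distinguishing Fekete sets from other configurations of that density, the expected answer being the Abrikosov lattice. The density theorem was sharpened in \cite{RS,Am}. Sandier and Serfaty \cite{SS}, and B\'etermin and Sandier \cite{BS} for the sphere, reduced the term of order $N$ in the energy to a minimization problem for infinite configurations.

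Computer-assisted proofs that $\Lambda$ solves the latter problem have recently been given by OpenAI \cite{O} and announced by Muratov and Simon \cite{MS}. The note \cite{MS} also states rigidity estimates on flat tori. Faulhuber and Petersen \cite{FP} prove uniqueness among periodic configurations for Gaussian energies, and \cite[Appendix B]{AR} bounds the number of non-hexagonal cells on the sphere. Our results rely on the preprints \cite{O,FP} through Theorem \ref{cert} below. A linear-time construction with a sublinear energy gap is presented in \cite{K}.

Several of our tools are borrowed. The use of Gaussians and Fourier minorants follows \cite{CK,PS}. Our competitor refines the zonal configurations of \cite{RSZ,BE} by concentrating their mismatch in dislocations, whose role in spherical crystals is familiar in physics \cite{BNT}. The labelling of a defect-free patch is as in \cite{Th}, and the linear stability of $\Lambda$ goes back to Tkachenko \cite{Tk}. We obtain analyticity by a version of Angenent's parameter trick \cite{An}. The algorithm combines multipole expansions \cite{GR} with recursion over separators, in the spirit of \cite{LT,Ar,Te}. These two devices alone would give the exponent $1/2$, since a cut passes near $\sqrt N$ points. Theorem \ref{T2} lowers it to $1/4$.

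\section{Gaussian energies and defects}

\subsection{Notation}
Throughout, $N$ is large and $L=\log N$. We write $a\lessapprox b$ if $a\le CL^Cb$. A quantity is \emph{negligible} if it is $O(N^{-A})$ for every $A$. A discrete set is identified with its counting measure. We use $\wh f(\xi)=\int f(x)\e^{-2\pi ix\cdot\xi}\dd x$. The dual lattice $\Lambda^*$ is a rotation of $\Lambda$.

Fix a radial function $g$ on $\R^2$ such that $0\le\wh g\le1$, $\wh g$ is of Gevrey class $3/2$, $\wh g=1$ for $|\xi|\le d/10$ and $\wh g=0$ for $|\xi|\ge d/5$. Convolution with $g$ reproduces polynomials, $g$ is entire, and
\begin{equation}\label{gdecay}
|\partial^\alpha g(x+ib)|\le C^{|\alpha|+1}\exp(-c|x|^{2/3}),\qquad x,b\in\R^2,\ |b|\le1.
\end{equation}

\subsection{Gaussian minorants}
Put $G_t(x)=\e^{-\pi t|x|^2}$, in any dimension, and $e_t=\sum_{\lambda\in\Lambda\setminus0}G_t(\lambda)$. We use the following result.

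\begin{thm}[\cite{O,FP}]\label{cert}
For every $t>0$ there is a real radial Schwartz function $f_t$ on $\R^2$ such that, with $q_t=G_t-f_t$,
\[
q_t\ge0,\qquad \wh f_t\ge0,\qquad q_t|_{\Lambda\setminus0}=0,\qquad \wh f_t|_{\Lambda^*\setminus0}=0,\qquad \wh f_t(0)-f_t(0)=e_t .
\]
For $1\le t\le2$ and $|x|\le d$, both $q_t(x)$ and $\wh f_t(x)$ are at least $c(d-|x|)^2$.
\end{thm}

The first assertion is \cite[Lemma 6.2]{O}, restated as \cite[Proposition 4.1]{FP}. The second is the certified margin of \cite{O}, in the form recorded in Steps 1--3 of the proof of \cite[Lemma 4.2]{FP}.

For $t\in[1,2]$ the function $q_t$ thus has a nondegenerate radial minimum at $|x|=d$. Hence every such $t$ belongs, for small $\delta$, to
\[
T_\delta=\{t\in[1,2]:\ q_t(x)\ge\delta(|x|-d)^2\text{ for }|x|\le d+2\delta\}.
\]
We fix $\delta\in(0,1/10)$ such that $T_\delta$ has positive outer measure.

\subsection{The excess}
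For $X\subset\Sigma$ with $\#X=N$, let $\nu$ be $X$ minus the area measure of $\Sigma$. Define
\begin{equation}\label{exc}
\cE_t(X)=\iint G_t(x-y)\dd\nu(x)\dd\nu(y)-\frac{Ne_{1/t}}t,\qquad \cE(X)=\int_0^\infty\cE_t(X)\frac{\dd t}t .
\end{equation}
Poisson summation gives $e_{1/t}/t=1+e_t-1/t$, and a cap of chordal radius $r$ has area $\pi r^2$. Therefore
\begin{equation}\label{exc2}
\cE_t(X)=\sum_{x\ne y}G_t(x-y)-Ne_t+N\e^{-tN}/t .
\end{equation}
By the formula
\begin{equation}\label{frul}
-\log|x|=\frac12\int_0^\infty\big(G_t(x)-\e^{-\pi t}\big)\frac{\dd t}t,
\end{equation}
the difference $H-\cE/2$ depends only on $N$. So Fekete sets minimize $\cE$.

\subsection{Three lemmas}\label{S:three}
Two distinct points of $X$ are \emph{neighbours} if their distance is at most $d+\delta$. Put
\[
\sigma(x)=\sum_{y\text{ neighbour of }x}(|x-y|-d)^2 .
\]
Let $\beta(x)=\sigma(x)+1$ if $x$ has fewer than six neighbours, and $\beta(x)=\sigma(x)$ otherwise.

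\begin{lem}\label{LA}
If $X$ is $c_0$-separated, then
$\sum_{x\in X}\beta(x)\le C\big(\cE(X)+\sqrt NL^C\big)$, where $C=C(c_0)$.
\end{lem}

This is proved in Section \ref{S:low}.

\begin{lem}\label{LB}
There is a set $X\subset\Sigma$ of $N$ points with $\cE(X)\lessapprox\sqrt N$.
\end{lem}

This is proved in Section \ref{S:up}.

\begin{lem}\label{LC}
Let $X$ be a Fekete set, $x_0\in X$, $r\ge1$ and $\rho=rL^7\le N^{1/4}$. If
$\sum_{x\in X\cap B(x_0,\rho)}\beta(x)\le L^{-4}$, then conclusions {\rm(1)} and {\rm(2)} of Theorem \ref{T2} hold.
\end{lem}

This is proved in Section \ref{S:reg}.

\begin{proof}[Proof of Theorem \ref{T2}]
By Dragnev \cite{D}, Fekete points on the unit sphere are at mutual distance at least $2/\sqrt{N-1}$. Hence $X$ is $1/2$-separated, and Lemmas \ref{LA} and \ref{LB} give $\sum\beta(x)\lessapprox\sqrt N$.

For each power of two $s\in[1,2N^{1/4}]$, choose a maximal $(s/2)$-separated subset of
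\[
\Big\{y\in\Sigma:\ \sum_{x\in X\cap B(y,s)}\beta(x)>L^{-4}\Big\}.
\]
By bounded overlap it has $\lessapprox\sqrt N$ points. Let $\cD$ be the union of these subsets and of an $N^{1/4}$-net of $\Sigma$ with $O(\sqrt N)$ points. If $\dist(x_0,\cD)\ge\rho=rL^7$, then $\rho\le N^{1/4}$. Taking $s\in[\rho,2\rho)$, we see that Lemma \ref{LC} applies.
\end{proof}

\subsection{Auxiliary lemmas}
We need a local rigidity property of packings. Its proof is in the appendix.

\begin{lem}\label{pack}
Given $c_0>0$, there are $K_0,\eta_0>0$ with the following property. Let $Y\subset\R^2$ be $c_0$-separated and let $y\in Y$. Suppose that $Y\cap B(y,K_0)$ is $(d-\eta_0)$-separated and that
$\int_{B(y,K_0)}|g*Y-1|^2\le\eta_0$.
Then at least six other points of $Y$ lie within distance $d+\delta/2$ of $y$.
\end{lem}

Let $D_1,D_2$ be the forward differences along two minimal vectors that generate $\Lambda$. We also use the standard discrete Sobolev inequality: on the part of $\Lambda$ in a disc or regular hexagon of radius $\rho\ge2$,
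\begin{equation}\label{sob}
\operatorname{osc}f\le C\sqrt{\log\rho}\,\|Df\|_{\ell^2}.
\end{equation}

\section{A lower bound for the excess}\label{S:low}

In this section we prove Lemma \ref{LA}. Since $G_t$ is positive definite on $\R^3$, \eqref{exc} gives $\cE_t\ge-Ne_{1/t}/t$. By \eqref{exc2} we also have $\cE_t\ge-Ne_t$. So the contribution of $t\notin[L^{-2},L^2]$ to $\cE$ is bounded below by a negligible quantity. From now on $t\in[L^{-2},L^2]$.

\subsection{Localization}
Let $\ell=N^{1/4}$ and $\chi=\ell^{-1}\chi_1(\cdot/\ell)$. Here $\chi_1\ge0$ is smooth and radial, is a positive constant on $B(0,1)$, is supported in $B(0,2)$, and has $\int\chi_1^2=1$.

For $p\in\Sigma$ let $\pi_p$ be the azimuthal equal-area projection centred at $p$, so that $|\pi_px|=|x-p|$. On $B(p,2\ell)$ it changes distances by a factor $1+O(N^{-1/2})$. For radial $F$ supported in $B(0,2\ell)$,
\begin{equation}\label{avg}
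\int_\Sigma F(\pi_px)\dd p=\int_{\R^2}F.
\end{equation}
Put $Y_p=\pi_p(X\cap B(p,2\ell))$ and $\nu_p=\chi\cdot(Y_p-1)$. With sums over $Y_p$,
\begin{align*}
\sum_{y\ne y'}\chi(y)\chi(y')G_t(y-y')
={}&R_{t,p}+2\sum_y\chi(y)(f_t*\chi)(y)\\
&-\int\chi\,(f_t*\chi)-f_t(0)\sum_y\chi(y)^2,
\end{align*}
where
\[
R_{t,p}=\sum_{y\ne y'}\chi(y)\chi(y')q_t(y-y')+\int\wh f_t\,|\wh{\nu_p}|^2\ \ge0 .
\]
Integrate in $p$. By \eqref{avg}, the terms after $R_{t,p}$ give $N(\int f_t\,(\chi*\chi)-f_t(0))$. We have $0\le1-\chi*\chi\le C|x|^2/\ell^2$ and $f_t\le G_t$, so
\[
\int f_t\,(\chi*\chi)\ge\wh f_t(0)-\int G_t\,(1-\chi*\chi)\ge\wh f_t(0)-\frac C{t^2\ell^2}.
\]
Note that this requires no quantitative decay of $f_t$.

On the left we use $\int\chi(\pi_px)\chi(\pi_px')\dd p\le1$ and
\[
G_t(\pi_px-\pi_px')\le G_t(x-x')+CN^{-1/2}G_{t/2}(x-x').
\]
Since $X$ is separated, the last term sums to $O(\sqrt NL^2)$. Hence
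\begin{equation}\label{loc}
\cE_t(X)\ge\sum_{x\ne x'}G_t(x-x')-Ne_t\ge\int_\Sigma R_{t,p}\dd p-C\sqrt NL^4 .
\end{equation}

\subsection{Proof of Lemma \ref{LA}}
For neighbours $x,x'$ we have $\int\chi(\pi_px)\chi(\pi_px')\dd p\ge c$. For $t\in T_\delta$ we also have $\wh f_t\ge c\,\wh g^{\,2}$. So for $t\in T_\delta$, \eqref{loc} gives
\[
\cE_t(X)\ge c\mathcal R-C\sqrt NL^4,\qquad
\mathcal R:=\sum_x\sigma(x)+\int_\Sigma\|g*\nu_p\|_{L^2}^2\dd p .
\]
By continuity this holds on the closure of $T_\delta$, which has positive measure. For the other values of $t$ we use $R_{t,p}\ge0$. Integration in $t$ yields
\begin{equation}\label{Rb}
c\mathcal R\le\cE(X)+\sqrt NL^5 .
\end{equation}

It remains to count the points with fewer than six neighbours. If $x\in B(p,\ell/2)$ is such a point, then one of the hypotheses of Lemma \ref{pack} fails for $Y_p$ at $\pi_px$. On $B(0,3\ell/4)$ we have $g*\nu_p=\chi(0)(g*Y_p-1)$ up to a negligible error, and $\chi(0)=c/\ell$. By separation, the number of such $x$ is therefore at most
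\[
C\sum_{x\in X\cap B(p,\ell)}\sigma(x)+C\ell^2\|g*\nu_p\|_{L^2}^2 .
\]
Integrating in $p$ and dividing by $\ell^2$, we find that the total number is at most $C\mathcal R$. The lemma follows from \eqref{Rb}. \qed

\section{A competitor with few dislocations}\label{S:up}

In this section we prove Lemma \ref{LB}. Put $K=L^3$.

\subsection{The excess of a locally affine configuration}
Let
\[
\Gamma=\{(i+j/2,\ j+1/2):i,j\in\Z\},\qquad J=\operatorname{diag}(d,1/d).
\]
Then $J\Gamma$ is congruent to $\Lambda$. The unit squares centred at the points of $\Gamma$ tile the plane, and we call them \emph{bricks}.

Consider a $c$-separated set $X$ together with a partition of $\Sigma$ into cells $C_x\subset B(x,C)$ of unit area. Call $x\in X$ \emph{$\eps$-affine} if there are $\gamma\in\Gamma$ and an injective area-preserving map $\Psi$, from the union of the bricks meeting $B(\gamma,4K)$ into $\Sigma$, with the following properties.
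\begin{itemize}
\item $\Psi$ maps bricks onto cells and their centres to the corresponding points of $X$. Its image contains $\Sigma\cap B(x,K)$, and $\Psi(\gamma)=x$.
\item $|\Psi(a)-x-A(a-\gamma)|\le\eps$ for a linear map $A:\R^2\to\R^3$ with $\det A^TA=1$ and $|A^TA-J^2|\le\sqrt\eps$.
\end{itemize}
Let $\eps(x)$ be the minimum of $1$ and the infimum of such $\eps$.

\begin{lem}\label{aff}
We have $\cE(X)\lessapprox1+\sum_x\eps(x)$.
\end{lem}

\begin{proof}
By separation the range $t\ge L^2$ is negligible. Let $t\in[L^{-2},L^2]$. The sum $\sum_{\gamma'\ne\gamma}G_t(A(\gamma'-\gamma))$ is a smooth function of the unimodular form $A^TA$. By hexagonal symmetry it is critical at $J^2$, and near $J^2$ its second derivatives are $\lessapprox1$. Hence
\[
\Big|\sum_{y\ne x}G_t(x-y)-e_t\Big|\lessapprox\eps(x)+N^{-1}.
\]
When $\eps(x)$ is not small, the same bound follows from separation. By \eqref{exc2}, this settles the range $t\in[L^{-2},L^2]$.

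Now let $t\le t_0=L^{-2}$. In $\R^3$ we have $\nu=-\operatorname{div}F$, where $F$ is the vector measure
\[
F=\sum_x\int_{C_x}\int_0^1(x-y)\,\delta_{y+s(x-y)}\dd s\dd y .
\]
Let $h_t=t^{3/2}G_t$ be the normalized Gaussian on $\R^3$. By Plancherel's theorem,
\[
\cE_t(X)\le t^{-3/2}\int\e^{-\pi|\xi|^2/t}|\wh\nu|^2\dd\xi\le Ct^{-1/2}\|h_{4t}*F\|_2^2 .
\]
This is $O(tN^2)$, so the range $t\le N^{-2}$ contributes $O(1)$.

For $N^{-2}\le t\le t_0$, write $h_{4t}*F=h_\tau*F_1$ with $F_1=h_{8t_0}*F$ and $\tau\in[4t,8t]$. Outside $\Omega=\{z:\dist(z,\Sigma)\le K/2\}$ the $L^2$ norm of $F_1$ is negligible. Moreover $h_\tau*1_\Omega\le CK\sqrt\tau$. The Cauchy--Schwarz inequality gives
\[
\cE_t(X)\le CK\|F_1\|_{L^2(\Omega)}^2+1 .
\]

Let $z\in\Omega$ and let $x$ be a nearest point of $X$. We claim that $|F_1(z)|\lessapprox\eps(x)+N^{-1}$. Since $|F_1|\le C$, we may assume that $\eps(x)$ is small. Up to an error of the claimed size, we may then replace $X$ and its cells by the affine images of $\Gamma$ and all its bricks. The measure $F$ becomes periodic in a plane. Its mean is zero because each brick is symmetric about its centre. After convolution with $h_{8t_0}$, the remaining Fourier modes sum to $O(\e^{-cL^2})$. This proves the claim.

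It follows that $\|F_1\|^2_{L^2(\Omega)}\lessapprox1+\sum\eps(x)$. Integration against $\mathrm dt/t$ costs one more factor $L$.
\end{proof}

\subsection{Zones}
On $\Sigma$ we use the longitude $\varphi\in\R/\Z$ and the area $a\in[0,N]$ of the polar cap above a point. The area element is $\mathrm d\varphi\dd a$. The metric is $l^2\mathrm d\varphi^2+l^{-2}\mathrm da^2$, where
\[
l(a)=\sqrt{4\pi a(1-a/N)},\qquad |l'|\le2\pi/l .
\]
Starting from a large integer constant $a_0$, put
\[
m_i=\lceil l(a_i)/d\rceil,\qquad a_{i+1}=a_i+k_im_i,
\]
with integers $k_i\in[\sqrt{m_i},4\sqrt{m_i}]$. We take $k_i=\lceil\sqrt{m_i}\rceil$ except at the last step. There we choose $k_i$ so that the final value $a_I$ satisfies $\sqrt N\le N/2-a_I\le C\sqrt N$. Note that $0\le m_i-m_{i-1}\le C\sqrt{m_i}$.

The southern hemisphere is treated by reflection. The two polar caps and the equatorial band have integer areas, of total size $O(\sqrt N)$. We cut them along meridians into cells of unit area and put a point in the middle of each.

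Consider the zone $a_i\le a\le a_{i+1}$ and write $m=m_i$, $k=k_i$. Use the area-preserving coordinates
\[
(\xi,\eta)=\big(m\varphi,(a-a_i)/m\big)\in Z:=(\R/m\Z)\times[0,k].
\]
In these coordinates the metric is $J^2+O(m^{-1/2})$, and the embedding $Z\to\Sigma$ has second derivatives $O(1/m)$. The bricks tile $Z$, but they do not match those of the preceding zone. We move them by an area-preserving map which confines the mismatch to $b=m-m_{i-1}$ points.

\subsection{Dislocations}
Define the sawtooth
\[
s(\xi)=-\{b\xi/m+k_{i-1}/2\},
\]
where braces denote the fractional part. In the first zone take $s=0$. The jumps of $s$ are at least $c\sqrt m$ apart.

Let $\vartheta_r$ be a standard even mollifier supported in $[-r,r]$. Let $\psi$ be smooth, equal to $1$ near $0$ and to $0$ on $[1/2,1]$. For a large constant $M$, and with $a_0$ so large that $m\ge M^2$, put
\[
S(\xi,y)=y\,\psi(y/k)\,(s*\vartheta_{y+M})(\xi),\qquad(\xi,y)\in Z .
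\]
Let $\varrho(\xi,y)=M+\min(\sqrt m,\varrho_0)$, where $\varrho_0$ is the distance from $(\xi,y)$ to the set of jumps of $s$ on the circle $y=0$.

If $s$ has no jump within distance $y+M$ of $\xi$, then near $(\xi,y)$ the convolution equals $s$, which is affine with slope $O(m^{-1/2})$. Otherwise $\varrho\le3(y+M)$, and the derivatives of order $j$ of the convolution are $O((y+M)^{-j})$. Since $y\le4\varrho$, in both cases
\[
|\nabla S|\le C,\qquad|\nabla^2S|\le C/\varrho,\qquad|\nabla^3S|\le C/\varrho^2,
\]
with $C$ independent of $M$. Set
\[
x=\xi+S_y(\xi,y),\qquad\eta=y+S_\xi(\xi,y).
\]
For large $M$, the maps $(\xi,y)\mapsto(x,y)$ and $(\xi,y)\mapsto(\xi,\eta)$ are diffeomorphisms of $Z$, and both have Jacobian $1+S_{\xi y}$. So $T:(x,y)\mapsto(\xi,\eta)$ is an area-preserving diffeomorphism of $Z$, with
\begin{equation}\label{Tb}
|\nabla T-I|\le C/\varrho,\qquad|\nabla^2T|\le C/\varrho^2 .
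\end{equation}
It is the identity for $y\ge k/2$. The points and cells of the zone are the images under $T$ of the points of $\Gamma$ and their bricks. Altogether we obtain a separated set of exactly $N$ points.

\subsection{Proof of Lemma \ref{LB}}
At points with $\varrho\le100K$ we use $\eps\le1\lessapprox\varrho^{-2}$. At the other points which are at distance more than $10K$ from the boundary of their zone, \eqref{Tb} and Taylor's formula give $\eps\lessapprox\varrho^{-2}$. The sum of $\varrho^{-2}$ over the zone is $O(b\log m+k)\lessapprox\sqrt m$.

Next consider the circle between zones $i-1$ and $i$. There the brick coordinates of zone $i-1$ are $((1-b/m)\xi,k_{i-1})$. At distance more than $M$ from the jumps, those of zone $i$ are
\[
(\xi+s(\xi),0),\qquad\xi+s(\xi)\equiv(1-b/m)\xi-k_{i-1}/2\pmod 1 .
\]
The two coordinate systems differ by a translation preserving $\Gamma$. So, within distance $20K$ of a point of the circle with $\varrho\ge80K$, they glue to one continuous, piecewise smooth map $\Psi$. Its derivative is within $C/\varrho$ of $OJ$ for a fixed isometry $O$. Hence the points within $10K$ of the circle have $\eps\lessapprox1/\varrho$, with $\varrho$ evaluated at the nearest point of the circle. This bound is trivial where $\varrho<80K$. These points contribute $\lessapprox b+\sqrt m\le C\sqrt m$.

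Zone $i$ has width comparable to $\sqrt{m_i}$, so $\sum_i\sqrt{m_i}\le C\sqrt N$. Finally, only $O(K\sqrt N)$ points lie within $10K$ of the polar caps or the equatorial band. Thus $\sum\eps(x)\lessapprox\sqrt N$, and Lemma \ref{aff} finishes the proof. \qed

\section{Analyticity away from the defects}\label{S:reg}

In this section we prove Lemma \ref{LC}. Put $\eps=L^{-2}$ and recall that $L^7\le\rho\le N^{1/4}$. We shall show that the equilibrium equations determine the displacement from the lattice in terms of its low frequencies.

\subsection{Labelling the points}
Use the stereographic projection that sends $x_0$ to $0$ and is isometric there. Let $z_j$ be the images of the points of $X$. On $B(x_0,\rho)$, distances change by a factor $1+O(N^{-1/2})$.

By hypothesis, each point in $B(0,0.95\rho)$ has at least six neighbours, all at distance $d+O(\eps)$, and all nearby distances are at least $d-O(\eps)$. So it has exactly six neighbours. They form a regular hexagon up to $O(\eps)$, and consecutive ones are neighbours of each other.

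Let $\Omega$ be a regular lattice hexagon centred at $0$, of side $0.9\rho+O(1)$. Starting at $0$ and proceeding triangle by triangle, we map the triangles of $\Lambda$ in $\Omega$ affinely onto triangles of neighbours, preserving orientation. This is consistent around each vertex and $\Omega$ is simply connected. We therefore obtain a well-defined map $\phi$ with $\phi(0)=0$. Being $(1+O(\eps))$-Lipschitz, it stays in $B(0,0.95\rho)$. Moreover
\[
\int_\Omega\dist^2(\nabla\phi,SO(2))\le C(\eps^2+\rho^2/N)\le C\eps^2 .
\]
By the rigidity theorem of \cite{FJM}, there is a rotation whose $L^2(\Omega)$ distance to $\nabla\phi$ is at most $C\|\dist(\nabla\phi,SO(2))\|_{L^2(\Omega)}$, with $C$ independent of the size of $\Omega$. Rotating the chart, we may assume that it is the identity. Write $\phi(\lambda)=z_\lambda=\lambda+u_\lambda$. By \eqref{sob},
\begin{equation}\label{ub}
\|Du\|_{\ell^2(\Omega)}\le C\eps,\qquad\|u\|_{\ell^\infty(\Omega)}\le C\eps\sqrt L .
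\end{equation}
The $z_\lambda$ leave no room for any other point of the configuration in $B(0,3\rho/4)$.

\subsection{A local form of the equilibrium equations}
In the chart, up to a constant,
\[
H=\sum_{i\ne j}\log\frac1{|z_i-z_j|}+2\sum_iW(z_i),\qquad W(z)=\frac{N-1}2\log\Big(1+\frac{\pi|z|^2}N\Big).
\]
A point at infinity, if there is one, is omitted from the sums. Write $\Delta W=2\pi m$, with the usual Laplacian. For $\alpha\neq0$ we have $|\partial^\alpha W|\le C_\alpha N^{1-|\alpha|/2}$. Hence $\nabla(g*W-W)$ and $g*m-m$ are negligible. Define
\[
V=g*\log|\cdot|-\log|\cdot|,\qquad P=g*\Big(W-\sum_j\log|\cdot-z_j|\Big).
\]
Then $|\nabla P|\le CN$. By Newton's theorem, $\nabla V(x)=-x|x|^{-2}h(x)$ with $h(x)=\int_{|y|>|x|}g$, and $\nabla h=-2\pi xg$. So \eqref{gdecay} gives
\begin{equation}\label{Vdecay}
|\partial^\alpha\nabla V(x)|\le C^{|\alpha|+1}\alpha!\exp(-c|x|^{2/3}),\qquad|x|\ge1/2 .
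\end{equation}
Since $X$ is a critical point of $H$, we have, up to negligible errors,
\begin{equation}\label{EL}
\sum_{j\ne i}\nabla V(z_i-z_j)+\nabla P(z_i)=0,\qquad \Delta P+2\pi\sum_jg(\cdot-z_j)=2\pi m .
\end{equation}

Define $\theta$ by $\wh\theta(\xi)=\wh g(\xi/2)$. Then $\wh\theta=1$ on the support of $\wh g$, and $\wh\theta$ is supported in $|\xi|<d/2$. By Poisson summation,
\begin{equation}\label{samp}
P(x)=\sum_{\mu\in\Lambda}P(\mu)\theta(x-\mu),\qquad\sum_{\mu\in\Lambda}g(x-\mu)=1,
\end{equation}
and the first formula also holds for $\nabla P$. We may thus regard $P$ as a function on $\Lambda$. We claim that
\begin{equation}\label{Pb}
\|DP\|_{\ell^2(B(0,0.6\rho))}\le C\eps .
\end{equation}

Since $\sum_{\mu\ne0}\nabla V(\mu)=0$, it follows from \eqref{ub}--\eqref{EL} that the values $\nabla P(z_\lambda)$, $|\lambda|\le0.7\rho$, have $\ell^2$ norm at most $C\eps$. For these $\lambda$,
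\[
\nabla P(\lambda)=\nabla P(z_\lambda)-\sum_\mu\nabla P(\mu)\big(\theta(\lambda-\mu+u_\lambda)-\theta(\lambda-\mu)\big).
\]
Let $\omega_1(\lambda)=\exp(-\dist(\lambda,B(0,0.6\rho))^{1/2})$. The region $|\lambda|>0.7\rho$ contributes negligibly to $\|\omega_1\nabla P\|_{\ell^2}$, so
\[
\|\omega_1\nabla P\|_{\ell^2}\le C\eps+C\eps\sqrt L\,\|\omega_1\nabla P\|_{\ell^2}.
\]
We absorb the last term. Integrating the sampling formula for $\nabla P$ along lattice edges then gives \eqref{Pb}.

For the rest of the section, $*$ denotes convolution on $\Lambda$. Let $\mathsf C$ be the lattice operator whose symbol on the Voronoi cell of $\Lambda^*$ is $4\pi^2|\xi|^2\wh\theta+1-\wh\theta$. On our function $P$ it acts as $-\Delta$. For a small function $w=(u,P):\Lambda\to\C^2\times\C$, define $\cF(w)=(\cF_1,\cF_2)$ by
\begin{align*}
\cF_1(\lambda)&=\sum_{\mu\ne0}\nabla V(\mu+u_\lambda-u_{\lambda-\mu})+\sum_\alpha\frac{u_\lambda^\alpha}{\alpha!}\,(\partial^\alpha\nabla\theta*P)(\lambda),\\
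\cF_2&=-\mathsf CP+2\pi\sum_{\alpha\ne0}\frac{(-1)^{|\alpha|}}{\alpha!}\,\partial^\alpha g*u^\alpha .
\end{align*}
The map $\cF$ commutes with lattice translations. By \eqref{samp} and Taylor expansion, the system \eqref{EL} takes the form $\cF(w)=(0,2\pi(m-1))$. Write $\cF=\cL+\cN$, where $\cL$ is the linear part.

\subsection{The linearized equations}
On the Voronoi cell of $\Lambda^*$, the symbol of $\cL$ is
\[
\cL(\xi)=\begin{pmatrix}\mathsf K(\xi)&2\pi i\,\wh\theta\,\xi\\-4\pi^2i\,\wh g\,\xi^T&-\mathsf C(\xi)\end{pmatrix},\qquad
\mathsf K(\xi)=\sum_{\mu\ne0}(1-\cos2\pi\xi\cdot\mu)\nabla^2V(\mu).
\]

\begin{lem}\label{det}
The modulus of $\det\cL(\xi)$ is comparable to $|\xi|^4$, and the adjugate of $\cL(\xi)$ is $O(|\xi|^2)$.
\end{lem}

\begin{proof}
The diagonal blocks are $O(|\xi|^2)$ and the other blocks are $O(|\xi|)$. This gives the upper bounds. Taking a Schur complement,
\[
\det\cL=-\mathsf C\det\mathsf M,\qquad\mathsf M=\mathsf K+2\pi\wh g\,\xi\xi^T/|\xi|^2 .
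\]
Now $\mathsf C\ge c|\xi|^2$, and $\operatorname{tr}\mathsf M\to2\pi$ as $\xi\to0$. So it suffices to show that $\mathsf M\ge c|\xi|^2$.

For a Schwartz function $f$ put $\mathsf M[f]=\sum_\mu(1-\cos2\pi\xi\cdot\mu)\nabla^2f(\mu)$. If $f$ is even, Poisson summation gives
\begin{equation}\label{poi}
\mathsf M[f]=4\pi^2\sum_{k\in\Lambda^*}\Big((k+\xi)(k+\xi)^T\wh f(k+\xi)-kk^T\wh f(k)\Big).
\end{equation}
By \eqref{frul}, $V=\frac12\int_0^\infty(G_t-\wt G_t)\dd t/t$, where $\wt G_t$ has Fourier transform $\wh g\,\wh G_t$. By \eqref{poi}, $\mathsf M[\wt G_t]=4\pi^2\xi\xi^T\wh g\,\wh G_t$. Since $\frac12\int\wh G_t\dd t/t=1/(2\pi|\xi|^2)$, we obtain
\[
\mathsf M=\frac12\int_0^\infty\mathsf M[G_t]\frac{\dd t}t=\frac12\int_0^\infty\big(\mathsf M[f_t]+\mathsf M[q_t]\big)\frac{\dd t}t .
\]
By Theorem \ref{cert} and \eqref{poi}, $\mathsf M[f_t]\ge0$. Every term of $\mathsf M[q_t]$ is nonnegative, because $q_t$ has a minimum at each $\mu\ne0$. The terms with $|\mu|=d$ and $t\in[1,2]$ give
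\[
\mathsf M\ge c\sum_{|\mu|=d}(1-\cos2\pi\xi\cdot\mu)\,\mu\mu^T .
\]
Any two of the three directions generate $\Lambda$. So at least two of them have $1-\cos2\pi\xi\cdot\mu\ge c|\xi|^2$, and $\mathsf M\ge c|\xi|^2$ follows.
\end{proof}

\subsection{Weighted estimates}
Put $\kappa=L^6/\rho=1/(rL)$. Let $\sG$ be the real lattice kernel with symbol $(1-\wh g(\xi/\kappa))\cL(\xi)^{-1}$. Let $\omega$ be either the constant $1$ or the weight $\exp(-(\kappa|\lambda|)^{1/2})$. Define
\begin{align*}
\|f\|_\omega&=\|\omega f\|_{\ell^\infty}+\|\omega Df\|_{\ell^2},\\
[h]_\omega&=\inf\big\{\|\omega h_0\|_{\ell^1}+\|\omega h_1\|_{\ell^2}+\|\omega h_2\|_{\ell^2}:\ h=h_0+D_1h_1+D_2h_2\big\}.
\end{align*}
We drop the subscript when $\omega=1$.

\begin{lem}\label{est}
For both choices of $\omega$ we have
\begin{align}
\|\sG*h\|_\omega&\le CL\,[h]_\omega,\label{Gb}\\
[\cN(w)-\cN(w')]_\omega&\le C(\|w\|+\|w'\|)\,\|w-w'\|_\omega\qquad\text{if }\|w\|,\|w'\|\le c.\label{Nb}
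\end{align}
Moreover $\cN$ is holomorphic on the ball $\|w\|<c$, with values in the space normed by $[\,\cdot\,]$.
\end{lem}

\begin{proof}
Since $\omega(\lambda+\mu)\le\omega(\lambda)\exp((\kappa|\mu|)^{1/2})$, Young's inequality holds with weights, provided the kernel is multiplied by $\exp((\kappa|\mu|)^{1/2})$.

The symbol $\cL$ is of Gevrey class $3/2$. By Lemma \ref{det}, the functions $\tau^2\cL(\tau\xi)^{-1}$ are bounded in that class on a fixed annulus, uniformly for small $\tau$. Decompose $\sG=\sum\sG_\tau$ by a Gevrey partition of unity into $O(L)$ pieces with frequencies $|\xi|\approx\tau$, where $\kappa\le\tau\le1$. Then
\begin{equation}\label{Gt}
|D^j\sG_\tau(\lambda)|\le C\tau^j\exp(-c(\tau|\lambda|)^{2/3}),\qquad j=0,1,2 .
\end{equation}
So the norms of $\sG$ in $\ell^\infty$, of $D\sG$ in $\ell^2$ and of $D^2\sG$ in $\ell^1$ are $O(L)$, even after multiplication by $\exp((\kappa|\lambda|)^{1/2})$. Young's inequality gives \eqref{Gb}.

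The discrete Leibniz rule and the Cauchy--Schwarz inequality give
\begin{equation}\label{prod}
\|ff'\|_\omega\le C\|f\|_\omega\|f'\|,\qquad[fh]_\omega\le C\min\big(\|f\|_\omega[h],\ \|f\|[h]_\omega\big).
\end{equation}
Suppose that a lattice kernel $k$ is bounded by $B\exp(-c|\lambda|^{2/3})$ and has vanishing sum. Write $k=\sum k(\mu)(\delta_\mu-\delta_0)$ and telescope along lattice paths close to straight segments. This gives $k=\sum D_ik_i$, where the $k_i$ obey a bound of the same type. If the first moments of $k$ also vanish, then each $k_i$ has sum zero, and so $k=\sum D_iD_jk_{ij}$. In that case
\begin{equation}\label{div}
[k*f]_\omega\le CB\|f\|_\omega .
\end{equation}
By Poisson summation this applies to $\partial^\alpha g$ and $\partial^\alpha\theta$ for $|\alpha|\ge2$, with $B=C^{|\alpha|}$.

The map $\cN$ is a sum of multilinear terms of three kinds:
\begin{enumerate}
\item $\partial^\alpha\nabla V(\mu)(u_\lambda-u_{\lambda-\mu})^\alpha/\alpha!$ with $|\alpha|\ge2$. We estimate two of the differences in $\ell^2$ and the others in $\ell^\infty$, which puts the term in $\ell^1$. The loss $|\mu|^2\exp(|\mu|^{1/2})$ is summable against \eqref{Vdecay}.
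\item $u^\alpha(\partial^\alpha\nabla\theta*P)/\alpha!$ with $\alpha\ne0$. Here we use \eqref{div} and then \eqref{prod}.
\item Constant multiples of $\partial^\alpha g*u^\alpha/\alpha!$ with $|\alpha|\ge2$. Here we use \eqref{prod} and then \eqref{div}.
\end{enumerate}
In each case the weight may be placed on any one argument, and the terms of degree $n$ have total norm at most $C^n$. This proves \eqref{Nb} and the holomorphy.
\end{proof}

\subsection{Proof of Lemma \ref{LC}}
Let $\zeta$ be a $(C/\rho)$-Lipschitz cutoff, equal to $1$ on $B(0,\rho/4)$ and to $0$ outside $B(0,\rho/2)$. With $u$ and $P$ coming from the Fekete set, put $\wt w=\zeta\cdot(u,P-P(0))$. By \eqref{ub}, \eqref{Pb} and \eqref{sob},
\[
\|\wt w\|\le C\eps\sqrt L=CL^{-3/2}.
\]
Let $g_\kappa=\kappa^2g(\kappa\,\cdot)$. By the definition of $\sG$ we have $\sG*\cL\wt w=\wt w-g_\kappa*\wt w$, so
\begin{equation}\label{wt}
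\wt w=g_\kappa*\wt w-\sG*\cN(\wt w)+\sG*\cF(\wt w).
\end{equation}

From now on $\omega$ is the decaying weight. We claim that $\|\sG*\cF(\wt w)\|_\omega$ is negligible. Put $s=(0,2\pi(m-1))$. The function $\cF(\wt w)-s$ is bounded on $\Lambda$. It is negligible on $B(0,\rho/8)$, by \eqref{EL} and the decay of the kernels. Since $\kappa\rho=L^6$, \eqref{Gt} shows that $\sG*(\cF(\wt w)-s)$ is negligible on $B(0,\rho/16)$. The kernel $\sG$ annihilates polynomials, so for every $j\ge1$ Taylor's formula gives
\[
|\sG*s|\le C_jN^{-j/2}\kappa^{-j-2}\le C_jN^{1/2-j/4}.
\]
Outside $B(0,\rho/16)$ we have $|\sG*\cF(\wt w)|\le CN$, and there the $\ell^2$ norm of $\omega$ is negligible. This proves the claim.

For $a\in\C^2$ with $|\operatorname{Im}a|<1/\kappa$, consider the equation
\begin{equation}\label{fix}
w=g_\kappa(\cdot+a)*\wt w-\sG*\cN(w).
\end{equation}
By \eqref{gdecay}, the first term on the right is holomorphic in $a$ and has norm at most $C_1L^{-3/2}$. By Lemma \ref{est}, the right side is a contraction of the ball $\|w\|\le2C_1L^{-3/2}$, with constant $O(L^{-1/2})$. Its fixed point $w^a$ is a uniform limit of iterates. Hence it is holomorphic in $a$, and real for real $a$.

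For $\lambda\in\Lambda$, the translate $w^0(\cdot+\lambda)$ solves \eqref{fix} with $a=\lambda$. By uniqueness,
\[
w^\lambda(0)=w^0(\lambda).
\]
Now subtract \eqref{fix} with $a=0$ from \eqref{wt}, and use Lemma \ref{est} with the decaying weight. We get
\[
\|\wt w-w^0\|_\omega\le CL^{-1/2}\|\wt w-w^0\|_\omega+\|\sG*\cF(\wt w)\|_\omega ,
\]
so $\|\wt w-w^0\|_\omega$ is negligible.

Let $v(a)\in\C^2$ be the $u$-component of $w^a(0)$. Then $v$ is holomorphic for $|a|<rL$ and $|v|\le CL^{-3/2}$. Moreover $u_\lambda-v(\lambda)$ is negligible for $|\lambda|\le2r$. The inverse stereographic projection extends holomorphically to $|z|\le N^{1/4}$ in $\C^2$, where it differs from $x_0+Oz$ by at most $C|z|^2/\sqrt N$. Its composition with $a\mapsto a+v(a)$ is the required map $\Phi$. \qed

\section{The algorithm}\label{S:alg}

In this section we prove Theorem \ref{T1}. We may assume that $A$ is a positive integer and that $N$ is large, since finitely many inputs can be handled by a table. Constants may now depend on $A$, but the exponents of $L$ do not.

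\subsection{Labelled cubes}
Let $n$ be an integer with $L^2\le n\le 2L^2$, and let $\eta$ be a power of two between $N^{-A-6}$ and $2N^{-A-6}$. Place $\Sigma$, with rational centre, well inside a dyadic cube of side $O(\sqrt N)$, which we call the \emph{root}. Replace the radius of $\Sigma$ by a rational number within $\eta$ of it, and let $\Sigma'$ be the $10\eta$-neighbourhood of the resulting sphere.

By a \emph{cube} we mean a half-open dyadic subcube of the root which has side at least $1$ and meets $\Sigma'$. There are $O(N)$ cubes. The \emph{moments} of a finite subset of $\eta\Z^3$ are the sums over it of the monomials of degree at most $2n$. Each cube $q$ carries a label of one of two kinds.

\begin{itemize}
\item A \emph{polynomial label} consists of a polynomial map $\Pi:\R^2\to\R^3$ of degree at most $n$ and an integer $h\in[-1,N]$. In a fixed basis of $\Lambda$, the coefficients of $\Pi$ are multiples of $2^{-n^2}$ of size at most $2^{n^2}$. Round the points $\Pi(\lambda)$, for $\lambda\in\Lambda$ with $|\lambda|^2\le hd^2$, to $\eta\Z^3$. Those which fall in $q\cap\Sigma'$ form the \emph{content} of $q$.
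\item A \emph{free label} on a unit cube is a set of at most $1000$ points of $q\cap\Sigma'\cap\eta\Z^3$, again called the content. A free label on a larger cube is a list of moments, each a dyadic rational with $O(nL)$ bits.
\end{itemize}

Each label has $O(L^9)$ bits and determines a list of moments, computable in polynomial time. Call two cubes of the same side $s$ \emph{close} if their centres are within $10s$ in the maximum norm. A labelling is \emph{admissible} if:
\begin{enumerate}
\item the children of a cube with a polynomial label have that same label;
\item the moments of each non-unit cube are the sums of those of its children;
\item the zeroth moment of the root is $N$;
\item distinct points in the contents of close (possibly equal) unit cubes are at least $1/4$ apart.
\end{enumerate}
The contents of the unit cubes then form a $1/4$-separated set $Y\subset\Sigma'$ of $N$ points.

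\subsection{The energy as a sum of local terms}
Let $x,y\in Y$. Either their unit cubes are close, or there is exactly one side $s$ at which their cubes $q,q'$ are not close while the parents are. In the latter case $x-y=c+z$, where $c$ is the difference of the centres, $|c|\ge11s$ and $|z|\le\sqrt3s$. We have
\[
\log|x-y|=\log|c|+\tfrac12\log(1+\tau),\qquad\tau=\frac{2c\cdot z+|z|^2}{|c|^2},\qquad|\tau|<\tfrac12 .
\]
Truncating the logarithmic series after $n$ terms gives a polynomial in $(x,y)$ of degree at most $2n$, with negligible error. Its sum over $x\in Y\cap q$ and $y\in Y\cap q'$ is a bilinear function of the moments of $q$ and $q'$.

We evaluate these bilinear terms, and the energies between close unit cubes, as rational numbers with error at most $\eta$. We give the value $+\infty$ to each violated constraint. This defines a function $\wt H$ on labellings, with
\begin{equation}\label{Ht}
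|\wt H-H(Y)|\le CN\eta\qquad\text{for admissible labellings.}
\end{equation}
It is a sum of $O(N)$ terms, each computable in polynomial time.

Let $q^*$ be the closed cube concentric with $q$ and $44$ times as large. We shall use two facts. If $q$ and $q'$ occur in the same term, then $q^*$ meets $(q')^*$. If $q'$ is the parent of $q$, then $q^*\subset(q')^*$.

\subsection{The labelling of a Fekete set}
Let $X$ be a Fekete set. Under a random rotation, each coordinate of a given point is uniformly distributed on an interval. So we may assume that no coordinate of a point of $X$ is within $N^{-4}$ of an integer. Moving the points by $O(\eta)$ then leaves them in their cubes.

Let $\cD$ be given by Theorem \ref{T2}. Call a cube of side $s$ \emph{crystalline} if its distance to $\cD$ is at least $2sL^7$. Children of crystalline cubes are crystalline, and only $\lessapprox\sqrt N$ cubes are not crystalline.

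Let $q$ be a maximal crystalline cube, of side $s$. If it contains no point of $X$, give it a polynomial label with $h=-1$. Otherwise apply Theorem \ref{T2} at a point $x_0\in X\cap q$, with $r=2s$. Let $\Pi$ be the Taylor polynomial of $\Phi$ of degree $n$, with rounded coefficients, and let $h=\lfloor4r^2/d^2\rfloor$. By Cauchy's estimates, $\Pi-\Phi$ is negligible for $|a|\le2r$. So the content of $q$ is obtained from $X\cap q$ by moving each point at most $2\eta$. The descendants of $q$ inherit its label.

In each non-crystalline unit cube, we round the points of $X$ to the grid and use a free label. The remaining cubes get the free labels dictated by constraint (2). We call the result the \emph{reference labelling}. It is admissible, and its value satisfies
\begin{equation}\label{ref}
\wt H\le\min H+CN^2\eta .
\end{equation}

Call a cube \emph{active} in a labelling if it is the root or its parent has a free label. Inactive cubes inherit their labels. The reference labelling has $M\lessapprox\sqrt N$ active cubes.

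\subsection{Separators}
For a box $B$ with integer vertices and sides parallel to the axes, let $V(B)$ be the set of cubes $q$ with $q^*$ in the interior of $B$. Suppose that $V(B)\ne\emptyset$. A \emph{cut} of $B$ is a plane perpendicular to a longest side, at an integer position in its middle third. A cut divides $B$ into boxes $B_1,B_2$, and
\[
V(B)=V(B_1)\sqcup S\sqcup V(B_2),
\]
where $S$ consists of those $q\in V(B)$ for which $q^*$ meets the plane. No term of $\wt H$ involves both $V(B_1)$ and $V(B_2)$.

\begin{lem}\label{sep}
Every such $B$ has a cut for which $S$ contains at most $C\sqrt{ML}$ cubes that are active in the reference labelling.
\end{lem}

\begin{proof}
Let $D$ be the length of the longest side, and choose the cut uniformly at random. A cube $q\in V(B)$ of side $s_q$ belongs to $S$ with probability at most $Cs_q/D$. Since all cubes meet $\Sigma'$, the set $V(B)$ contains at most $C(D/s)^2$ cubes of each side $s$. Hence the expected number of active cubes in $S$ is at most
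\[
\frac CD\sum_{q\in V(B)\text{ active}}s_q\le\frac CD\sqrt M\Big(\sum_{q\in V(B)}s_q^2\Big)^{1/2}\le C\sqrt{ML}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Fix an absolute constant $C_2$ and an integer $w$ of order $N^{1/4}L^{C_2}$ that exceeds the bound of Lemma \ref{sep}. We define a recursive procedure. Its input is a box $B$, together with labels on the separators of the cuts that led to $B$. Its output is a labelling of $V(B)$. The \emph{cost} of such a labelling is the sum of the terms of $\wt H$ that involve $V(B)$. These terms involve only $V(B)$ and the earlier separators, so the cost is well defined.

If $V(B)$ is empty, there is nothing to do. Otherwise the procedure runs through all cuts of $B$. For each cut it runs through all labellings of $S$ which obey constraint (1) and have at most $w$ active cubes. The parent of a cube of $S$ lies in $S$ or in an earlier separator, so such a labelling is determined by the list of its active cubes and their labels. For each choice, the procedure calls itself on $B_1$ and on $B_2$. It returns a combination of least cost, or reports infinite cost if it finds none of finite cost.

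We start from a box of side $O(\sqrt N)$ for which $V(B)$ is the set of all cubes. Each call makes at most $\exp(CwL^9)$ recursive calls, and the depth is $O(L)$. So the time is at most $\exp(CwL^{10})$, and the space is polynomial.

Suppose that a call receives the reference labels. By Lemma \ref{sep}, one of its choices is the reference labelling of some $S$. By induction, the cost it returns is at most that of the reference labelling of $V(B)$. In particular the final output satisfies \eqref{ref}, and so it is admissible. By \eqref{Ht}, its point set $Y$ has $H(Y)\le\min H+CN^2\eta$.

Finally, project $Y$ radially to $\Sigma$, rescale to the unit sphere, and replace each point by a rational point of that sphere within $\eta/N$. Since $Y$ is $1/4$-separated, the gap to the minimal energy changes by $O(N^2\eta)$. It is therefore at most $N^{-A}$. \qed

\section{The Ginibre case}\label{S:gin}

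In this section we prove Theorem \ref{T3}. Now $\Sigma$ is the disc of area $N$. Fekete sets lie in $\Sigma$ and are $c_0$-separated for some $c_0>0$, by \cite[Theorem 1.1 and Lemma 6.1]{AOC}.

\subsection{The excess}
Define $\cE$ by \eqref{exc}. On $\Sigma$, the logarithmic potential of the area measure is a constant minus $\pi|x|^2/2$. So $H-\cE/2$ is again constant for $X\subset\Sigma$. For separated $X$, formula \eqref{exc2} is replaced by
\begin{align*}
\cE_t(X)-\sum_{x\ne y}G_t(x-y)+Ne_t
&=2\sum_x(G_t*1_{\Sigma^c})(x)-\int_\Sigma G_t*1_{\Sigma^c}\\
&=O\big(\sqrt N(t^{-1}+t^{-3/2})\big).
\end{align*}
The integral of this error against $\mathrm dt/t$ over $t\ge L^{-2}$ is $\lessapprox\sqrt N$.

\subsection{The three lemmas}
For Lemma \ref{LA}, only the range $t\in[L^{-2},L^2]$ needs a new argument. Place $\Sigma$ well inside a flat torus $\R^2/k\Lambda$, with $k$ an integer of order $\sqrt N$. Add to $X$ the points of $\Lambda$ at distance at least $1$ from $\Sigma$. Then delete $O(\sqrt N)$ of the added points, or insert $O(\sqrt N)$ centres of their triangles, so as to get a separated set $X'$ of exactly $k^2$ points. For these $t$,
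\[
\Big|\sum_{x\ne y\in X'}G_t(x-y)-k^2e_t-\cE_t(X)\Big|\lessapprox\sqrt N,
\]
where distances in $X'$ are taken in the torus. The argument of Section \ref{S:low} applies to $X'$, with translations in place of the maps $\pi_p$. It bounds the sum of $\beta$ over $X'$. On $X$, the two versions of $\beta$ differ only at the $O(\sqrt N)$ points near $\partial\Sigma$. This proves Lemma \ref{LA} for the disc.

For Lemma \ref{LB}, use the construction of Section \ref{S:up} with $l(a)=\sqrt{4\pi a}$, and stop when $\sqrt N\le N-a_I\le C\sqrt N$. The outer ring takes the place of the equatorial band. Lemma \ref{aff} holds, with $\sqrt N$ added on the right, for $\Sigma$ viewed as a flat disc in $\R^3$. Here we put $\eps(x)=1$ within distance $10K$ of $\partial\Sigma$.

For Lemma \ref{LC}, no projection is needed, and $W=\pi|z|^2/2$, $m=1$. The bound on $\nabla P$ becomes $C(N+|z|)$, which serves equally well in the tail estimates. The structure theorem follows as in \S\ref{S:three}.

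\subsection{The algorithm}
We use all dyadic subsquares of side at least $1$ of a root square containing $\Sigma$, and drop the restriction to $\Sigma'$. The constants $1/4$ and $1000$ are adapted to $c_0$. The term $\pi\sum|x|^2$ is a function of the moments of the root.

To keep the points away from the grid lines, put the centre of the disc at the centre of a unit square and rotate $X$ at random. A given point falls within $N^{-4}$ of a given grid line with probability $O(N^{-2})$. There are $O(N^{3/2})$ pairs of a point and a line, so some rotation avoids all these events. The rest of Section \ref{S:alg} is unchanged, except that the final projection is omitted. \qed

\section*{Appendix: The proof of Lemma \ref{pack}}

Suppose that the lemma fails. Take counterexamples with $y=0$, $K_0\to\infty$ and $\eta_0\to0$. A subsequence converges locally to a $d$-separated set $Y\ni0$ with $g*Y\equiv1$. To reach a contradiction, it suffices to show that $Y$ is a rotation of $\Lambda$.

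Since $g*Y=1$, the set $Y$ has no arbitrarily large holes. So its Voronoi cells $V_y$ have bounded diameter. By Fejes T\'oth's inequality for circle packings \cite{FT}, $\eps_y:=|V_y|-1\ge0$. Equality holds only when $V_y$ is a regular hexagon circumscribed about $B(y,d/2)$.

We claim that $V_y$ differs from such a hexagon by a set of area $O(\eps_y)$. This is trivial unless $\eps_y$ is small. In that case, by compactness and the equality case, $V_y$ is determined by six points that nearly form a regular hexagon. Their distances from $y$ are $d+h_i$, with $h_i\ge0$ small. Put $h=\max h_i$. By separation, the six angles at $y$ are at least $\pi/3-Ch$, so they all equal $\pi/3+O(h)$. Thus $V_y$ is within $O(h)$ of a regular hexagon. Rotating a side of the regular hexagon about $y$ does not change its area to first order. Hence $\eps_y=c\sum h_i+O(h^2)\ge c'h$, which proves the claim.

For large $T$ let $\varphi(x)=\exp(-\sqrt{1+|x/T|^2})$, so that $|\nabla^j\varphi|\le C_jT^{-j}\varphi$. From $g*Y=1$ we get $\sum_y(g*\varphi)(y)=\int\varphi$, and similarly for $\Delta\varphi$. Since $g$ reproduces polynomials, Taylor's formula yields
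\[
\sum_y\varphi(y)=\int\varphi+O(1/T),\qquad\sum_y\Delta\varphi(y)=O(1/T).
\]
By the claim and the symmetry of the hexagon, there is an absolute constant $c$ with
\[
\int_{V_y}\varphi=(1+\eps_y)\varphi(y)+c\,\Delta\varphi(y)+O(\eps_yT^{-1}+T^{-3})\,\varphi(y).
\]
Summing over $y$ gives $\sum_y\eps_y\varphi(y)=O(1/T)$. Letting $T\to\infty$, we conclude that every $\eps_y$ vanishes. So all the cells are regular hexagons of unit area, and $Y$ is a rotation of $\Lambda$. \qed

\end{document}
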